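# The algebraic K-theory of modular group algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite group $G$ and every perfect field $k$ of characteristic $p$, we express the $p$-part of $K_*(kG)$ through the ordinary homology of compact Lie groups built from centralizers in $G$. For finite $k$ we deduce closed formulas in all degrees when the Sylow $p$-subgroups are abelian, dihedral, semidihedral or quaternion. For arbitrary $G$ we find the asymptotic size of the mod $p$ K-groups. The method also computes the K-theory of $k[y_1,\dots,y_r]/(y_1^{a_1},\dots,y_r^{a_r})$ for all exponents.

## 1. Introduction

Let $k$ be a perfect field of characteristic $p$. Write $W=W(k)$, $W_j=W/p^j$, and $\varphi$ for the Frobenius of $W$. Let $A$ be the group algebra of a finite group or a truncated polynomial algebra over $k$, with radical $J$. For $n\ge1$,
$$K_n(A)\cong K_n(A/J)\oplus K_n(A)_p,\qquad K_n(A)_p\cong \mathrm{TC}_n(A),$$
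where $K_n(A)_p$ is the $p$-primary part and TC is $p$-completed ([HM1], [GH]; see [Mo, §4.3]). For finite $k$ these groups are finite, and the first summand is known by Quillen. The problem is to find $K_n(A)_p$.

### Previous results

Computations in all degrees were known in the following cases.

* Hesselholt and Madsen [HM2] treated $k[y]/(y^a)$, and hence cyclic $p$-groups.
* Angeltveit, Gerhardt, Hill and Lindenstrauss [AGHL] treated several variables when $p$ divides none of the exponents. In the other cases, which include all noncyclic abelian $p$-groups, they obtained a spectral sequence.
* Vogeli [Vo] treated groups with Sylow subgroup of order $p$ and no element of order $p\ell$, for $\ell\ne p$ prime.
* Moselle [Mo], using cyclic assembly [LRRV], treated elementary abelian $p$-groups and the groups $\mathrm{SL}_2,\mathrm{PSL}_2,\mathrm{GL}_2,\mathrm{PGL}_2$ in defining characteristic.

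More is known for $K_1$ and $K_2$; see for example [GJJ] and [GT]. I know of no earlier computation in all degrees for a nonabelian $p$-group.

### New results

For $g\in G$ with centralizer $C(g)$, define compact Lie groups
$$\Lambda(g)=(C(g)\times\mathbb R)/\langle(g,-1)\rangle,\qquad \Lambda'(g)=(C(g)\times\mathbb R)/\langle(g^p,-1)\rangle$$
and homomorphisms
$$\rho:\Lambda'(g)\to\Lambda(g),\quad (c,\theta)\mapsto(c,p\theta),\qquad\qquad \psi:\Lambda'(g)\hookrightarrow\Lambda(g^p),\quad (c,\theta)\mapsto(c,\theta).$$
We write $\Lambda_G(g)$ when the ambient group matters. Sums over $[g]$ run over conjugacy classes.

**Theorem A.** *For every finite group $G$ and perfect field $k$ there is a fibre sequence*
$$\mathrm{TC}(kG)\longrightarrow\bigoplus_{[g]}C_*(B\Lambda'(g);W)\xrightarrow{\ \rho-\varphi\psi\ }\bigoplus_{[g]}C_*(B\Lambda(g);W).$$
*In particular, let $Y_G$ be the homotopy coequalizer of $\rho,\psi:\coprod B\Lambda'(g)\rightrightarrows\coprod B\Lambda(g)$. Then*
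$$K_n(\mathbb F_pG)_p\cong H_{n+1}(Y_G;\mathbb Z_p)\qquad(n\ge1).$$

For general $G$ this reduces the problem to group homology. The next theorems evaluate the answer. For a finitely generated $\mathbb Z_p$-module $M$, let $[M]$ record the cyclic summands of its torsion subgroup, as an element of the free abelian group on the symbols $[\mathbb Z/p^j]$, $j\geq 1$. If $M$ is finite, then $[M]$ determines $M$ up to isomorphism.

**Theorem B.** *Suppose $k$ is finite and $G$ has abelian Sylow $p$-subgroups. For $n\ge1$,*
$$[K_n(kG)_p]=\sum_{[g]}\ \sum_{0\le j<n/2}\Big(\big[H_{n-2j}(C(g)/\langle g^p\rangle;W)\big]-\big[H_{n-2j}(C(g)/\langle g\rangle;W)\big]\Big).$$

**Theorem C.** *Suppose $k$ is finite, $p=2$, and the Sylow $2$-subgroups of $G$ are dihedral, semidihedral or generalized quaternion. Call $g$ exceptional if it has even order and $C(g)$ has a nonabelian Sylow $2$-subgroup. Write $2^{a(g)+1}$ for the order of that subgroup. For $n\ge1$,*
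$$[K_n(kG)_2]=\sum_{[g]}\Big([H_n(B\Lambda'(g);W)]-[H_n(B\Lambda(g);W)]\Big)+\varepsilon_n\sum_{[g]\text{ exceptional}}\big([W_{a(g)}]-[W_{a(g)-1}]\big),$$
*where $\varepsilon_n=1$ if $n\equiv1\pmod4$ and $\varepsilon_n=0$ otherwise.*

*For example, if $Q$ is quaternion of order $2^{a+1}$ and $i\geq1$, then $K_{2i}(kQ)=0$ and*
$$K_{2i-1}(kQ)_2\cong(W_{a+1}\oplus W_{a-1})^{\lfloor i/2\rfloor}\oplus W_a^{\,i\bmod 2}\oplus k^{2i}\oplus\bigoplus_{c=1}^{a-2}W_c^{\,i2^{a-2-c}}.$$

Theorems B and C cover all group algebras of finite or tame representation type over finite fields. They also cover $\mathrm{SL}_2(\mathbb F_q)$ in every characteristic.

**Theorem D.** *Let $k$ be perfect and $A=k[y_1,\dots,y_r]/(y_1^{a_1},\dots,y_r^{a_r})$, with arbitrary $a_i\ge2$. For $n\geq1$, the group $K_n(A)_p$ is a finite sum of groups $W_j$. For $e\geq1$, the number of summands with $j\ge e$ is the coefficient of $x^n$ in*
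$$\frac{x}{(1+x)(1-x^2)}\Big(\prod_iS_{a_i}^{e-1}-\prod_iS_{a_i}^{e}\Big),$$
*where, with $e$ fixed and $h\in\{e-1,e\}$ an upper index,*
$$S_a^h=(1+x)\sum_{m\ge1,\ p^h\mid m,\ a\nmid m}x^{2\lfloor m/a\rfloor}+\begin{cases}(1-x)^{-1}&p^e\mid a,\\ 1&p^e\nmid a.\end{cases}$$
*In particular, let $G$ be an abelian $p$-group with $r_e$ cyclic factors of order at least $p^e$. For $A=kG$ the series is*
$$\big(|G^{p^{e-1}}|-|G^{p^e}|\big)\,\frac{x}{(1-x)^{r_e-1}(1-x^2)^2},$$
*where $G^m$ is the subgroup of $m$-th powers.*

The last result is an analogue of Quillen's theorem on the growth of group cohomology.

**Theorem E.** *Let $k$ be finite and let $G$ be any finite group of $p$-rank $r\ge1$. Then*
$$\dim_{\mathbb F_p}K_n(kG;\mathbb Z/p)=(1-p^{-r})\sum_{j\ge0}\dim_{\mathbb F_p}\mathrm{HH}_{n-2j}(kG)+O(n^{r-1})=c\,n^r+O(n^{r-1})$$
*for some $c>0$. In particular, the K-groups determine the $p$-rank.*

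The use of free loop spaces and power maps goes back to Bökstedt, Hsiang and Madsen [BHM]. We use spaces with Frobenius lifts, as in [NS], [Mc] and [Mo]. The right-hand term in Theorem A is the cyclic homology of $W[G]$, described by Burghelea [Bu].

The main point of the proof is that TC of the *free* space with Frobenius lift has a single homotopy group. Resolving $LBG$ by free objects then leaves only ordinary homology.

## 2. Proof of Theorem A

In this section actions and colimits are homotopy coherent, and spectra are $p$-completed. Put $\mathbb T=\mathbb R/\mathbb Z$.

For a $\mathbb T$-space $X$, let $X'$ be $X$ with the action pulled back along $p:\mathbb T\to\mathbb T$. There is a natural map $\rho:X'_{h\mathbb T}\to X_{h\mathbb T}$, with fibre $BC_p$. A *Frobenius lift* is a $\mathbb T$-map $\psi:X'\to X$, or equivalently an equivariant map $X\to X^{hC_p}$. Let $\mathcal F$ be the $\infty$-category of pairs $(X,\psi)$. A Frobenius lift makes $\Sigma^\infty_+X$ a $p$-cyclotomic spectrum, and we put
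$$\Phi(X)=\mathrm{TC}(\mathrm{THH}(k)\otimes\Sigma_+^\infty X).$$

We use three known results.

1. For a monoid $M$, there is a natural equivalence $\mathrm{TC}(k[M])\simeq\Phi(B^{\rm cy}M)$. For a group, $B^{\rm cy}G\simeq LBG$, and $\psi$ traverses a loop $p$ times [NS, §IV.3].
2. The functor $\mathrm{TC}/p$ preserves colimits of connective cyclotomic spectra [CMM, Theorem 2.7]. Colimits in $\mathcal F$ and in cyclotomic spectra are computed on underlying objects. Hence $\Phi$ preserves colimits.
3. For $R$ smooth over $k$, there is a natural isomorphism $\mathrm{TR}_*(R;p)\cong W\Omega_R^*$ commuting with $F$ [He]. Also, $\mathrm{TC}(R)$ is the fibre of $1-F$ on $\mathrm{TR}(R;p)$.

**Theorem 2.1.** *For $X\in\mathcal F$ there is a natural fibre sequence*
$$\Phi(X)\to C_*(X'_{h\mathbb T};W)\xrightarrow{\ \delta=\rho-\varphi\psi\ }C_*(X_{h\mathbb T};W).$$

The free object of $\mathcal F$ on a $\mathbb T$-space $Z$ is
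$$\mathrm{Fr}(Z)=Z\sqcup Z'\sqcup Z''\sqcup\cdots,$$
where $\psi$ shifts the summands. In particular, $L=\mathrm{Fr}(\mathbb T)$ is the space of loops in $S^1$ whose degree is one of $1,p,p^2,\dots$. Let $[l]$ denote the map induced by the degree $l$ self-map of the target $S^1$.

**Lemma 2.2.** *We have $\Phi(L)\simeq\Sigma^{-1}W$, and $[p]$ acts on $W$ as $\varphi^{-1}$.*

*Proof.* We first compute the reduced TC of $k[y]$. For $0<m\in\mathbb Z[1/p]$, let $p^{u(m)}$ be the denominator of $m$. By [Il, I.2], the reduced de Rham–Witt complex of $k[y]$ consists of the following series.

* In degree $0$: $\sum a_my^m$ with $a_m\in p^{u(m)}W$ and $v_p(a_m)\to\infty$.
* In degree $1$: $\sum a_my^m\,d\log y$ with $a_m\in W$ and $v_p(a_m)+u(m)\to\infty$.

In both degrees, $F$ replaces $ay^m$ by $\varphi(a)y^{pm}$.

In degree $1$, the operator $F$ is bijective and $\sum_{j\ge0}F^{-j}$ converges on every element. So $1-F$ is bijective.

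In degree $0$, the map $1-F$ is injective because coefficients tend to zero. Its cokernel is the completed sum $M=\widehat\bigoplus_{l}Wy^l$ over positive integers $l$ prime to $p$, via the surjection
$$\sum a_my^m\mapsto\sum_{l}\Big(\sum_{j\in\mathbb Z}\varphi^{-j}(a_{p^jl})\Big)y^l.$$
Indeed, this map kills the image of $1-F$. If it kills $a$, put $b_m=\sum_{j\ge0}\varphi^j(a_{m/p^j})\in p^{u(m)}W$. Then $b$ is finitely supported modulo each power of $p$, and $(1-F)b=a$.

Thus the reduced TC of $k[y]$ is $\Sigma^{-1}M$. The map $[l]$ is induced by $y\mapsto y^l$, so $[p]$ acts on $M$ as $\varphi^{-1}$.

On the other hand, $B^{\rm cy}\mathbb N\simeq *\sqcup\coprod_{p\nmid l}L_l$ in $\mathcal F$, where $L_l\subset LS^1$ consists of the loops of degrees $lp^j$, $j\geq 0$. On each component, $[l]:L\to L_l$ is a degree $l$ map of circles. It therefore induces an equivalence on $\Phi$.

It follows that $\Phi(L)=\Sigma^{-1}N$ for a summand $N$ of $M$, and that $M=\widehat\bigoplus_{p\nmid l}[l]N$. Divide $M$ by the closure of $\sum_{l>1,\,p\nmid l}[l]M$. The two descriptions of $M$ identify the quotient with $W$ and with $N$, compatibly with $[p]$. ∎

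*Proof of Theorem 2.1.* Evaluation at $\mathbb T$ identifies colimit-preserving functors from $\mathbb T$-spaces to $p$-complete spectra with $p$-complete spectra carrying a $\mathbb T$-action. By the lemma, $\Sigma\Phi\,\mathrm{Fr}$ corresponds to the Eilenberg–Mac Lane spectrum $W$. Its automorphism space is discrete, so the action is trivial. Hence, naturally in $Z$,
$$\Sigma\Phi(\mathrm{Fr}\,Z)\simeq C_*(Z_{h\mathbb T};W).$$

Let $\iota:\mathrm{Fr}(Z')\to\mathrm{Fr}(Z)$ be the inclusion of all summands but the first. It induces a transformation $C_*(Z'_{h\mathbb T};W)\to C_*(Z_{h\mathbb T};W)$ of colimit-preserving functors. This corresponds to an equivariant map $C_*(BC_p;W)\to W$. The source is connective and the target is discrete, so the map is determined by its effect on $\pi_0$.

To find this effect, precompose with the $\mathbb T$-map $p:\mathbb T\to\mathbb T'$, which induces the identity on $H_0=W$. The composite $\mathrm{Fr}(\mathbb T)\to\mathrm{Fr}(\mathbb T')\to\mathrm{Fr}(\mathbb T)$ sends the identity loop to a loop of degree $p$. By freeness it is homotopic to $[p]$. Therefore $\iota$ induces $\varphi^{-1}\rho$.

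Finally, for $X,Y\in\mathcal F$, the space $\mathrm{Map}_{\mathcal F}(X,Y)$ is the equalizer of the two maps $\mathrm{Map}_{\mathbb T}(X,Y)\rightrightarrows\mathrm{Map}_{\mathbb T}(X',Y)$ given by $\psi_Y$ and $\psi_X$. So $X$ is naturally the coequalizer of
$$\iota,\ \mathrm{Fr}(\psi):\mathrm{Fr}(X')\rightrightarrows\mathrm{Fr}(X).$$
Thus $\Sigma\Phi(X)$ is the cofibre of $\varphi^{-1}\rho-\psi$. Composing this map with the automorphism $\varphi$ gives the theorem. ∎

*Proof of Theorem A.* The component of $LBG$ indexed by $[g]$ is $X_g=P_g/C(g)$, where
$$P_g=\{\gamma:\mathbb R\to EG\mid\gamma(t+1)=g\gamma(t)\}$$
is contractible. The group $\Lambda(g)$ acts on $P_g$ by $((c,\theta)\gamma)(t)=c\gamma(t+\theta)$. Its subgroup $C(g)$ acts freely, and $\Lambda(g)/C(g)=\mathbb T$ acts on $X_g$ by rotation. Hence $(X_g)_{h\mathbb T}\simeq B\Lambda(g)$.

Letting $\Lambda'(g)$ act through $\rho$ gives $(X_g')_{h\mathbb T}\simeq B\Lambda'(g)$ and identifies the two meanings of $\rho$. The map $P_g\to P_{g^p}$, $\gamma(t)\mapsto\gamma(pt)$, is equivariant for the inclusion $\Lambda'(g)\subset\Lambda(g^p)$. This identifies the two meanings of $\psi$. Now apply Theorem 2.1. The spaces have finite type, so no completion is needed. ∎

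## 3. A counting lemma

Let $k$ be finite, and let $X\in\mathcal F$ have finitely generated homology in each degree. Put
$$E_n=\pi_n\Phi(X),\qquad\mathcal B_n=H_n(X'_{h\mathbb T};W),\qquad\mathcal A_n=H_n(X_{h\mathbb T};W),$$
$$U_n(s)=\operatorname{coker}\big(\delta:H_n(X'_{h\mathbb T};W_s)\to H_n(X_{h\mathbb T};W_s)\big).$$
For pointed $X$ we may use reduced groups throughout, since Theorem 2.1 is natural.

Let $\ell_s(M)=\log_p|M[p^s]|$. These numbers, for $s\ge1$, determine $[M]$. The next lemma therefore removes all extension problems.

**Lemma 3.1.** *Suppose $E_n$ is finite for $n\ge1$, and $U_1(s)=0$ for all $s$. Then for all $n,s\ge1$,*
$$\ell_s(E_n)=\ell_s(\mathcal B_n)-\ell_s(\mathcal A_n)+\log_p|U_{n+1}(s)|.$$

*Proof.* Put $\Delta_n=\ell_s(E_n)-\ell_s(\mathcal B_n)+\ell_s(\mathcal A_n)$ and $u_n=\log_p|U_n(s)|$. There is an exact sequence
$$0\to U_{n+1}(s)\to\pi_n(\Phi(X)/p^s)\to H_n(X'_{h\mathbb T};W_s)\to H_n(X_{h\mathbb T};W_s)\to U_n(s)\to0.\tag{1}$$
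The modules $\mathcal A_n$ and $\mathcal B_n$ have the same rank, because $\rho$ is a rational equivalence. Counting orders in (1) by universal coefficients gives
$$\Delta_n+\Delta_{n-1}=u_{n+1}+u_n\qquad(n\ge1).$$
The modules $\mathcal A_0$ and $\mathcal B_0$ are torsion-free. Since $U_1(1)=0$, Nakayama's lemma shows that $\mathcal B_1\to\mathcal A_1$ is onto. Hence $E_0\subset\mathcal B_0$ is torsion-free, and $\Delta_0=0=u_1$. By induction, $\Delta_n=u_{n+1}$. ∎

## 4. Abelian subgroups and Theorem B

Take $X=LBG$ and $k$ finite.

**Proposition 4.1.** *If $G$ is abelian, then $U_n(s)=0$ for all $n,s\ge1$.*

*Proof.* All homology in this proof has coefficients in $W_s$. Here $\Lambda'(g)=\Lambda(g^p)$ and $\psi$ is the identity. So in $U_n(s)$ we have
$$\rho^e x\equiv\varphi^ex\qquad\text{for }x\in H_n(B\Lambda(h^{p^e})),\tag{2}$$
where $\rho^e:\Lambda(h^{p^e})\to\Lambda(h)$ is the surjection $(c,\theta)\mapsto(c,p^e\theta)$. Its kernel is cyclic of order $p^e$, generated by $(h,-p^{-e})$.

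Let $U(g)$ be the image of $H_n(B\Lambda(g))$ in $U_n(s)$. By (2), $U(g^p)\subseteq U(g)$.

*Step 1: if $p$ divides the order of $g$, then $U(g)=U(g^p)$.* Write $g=h^{p^e}$ with $e$ maximal. Since $g\notin G^{p^{e+1}}$, there is a homomorphism $\chi:G\to\mathbb Z/p^{e+1}$ with $\chi(g)\ne0$. Then $\chi(h)$ is a generator and $\chi(g^p)=0$.

So $(c,\theta)\mapsto\chi(c)$ is defined on $\Lambda(g^p)$, and is an isomorphism on the kernel of $\rho^{e+1}:\Lambda(g^p)\to\Lambda(h)$. This surjection therefore splits, and is onto on homology. By (2),
$$U(g^p)\subseteq U(g)\subseteq U(h)=U(g^p).$$

*Step 2: if $g$ has order prime to $p$, then $U(g)=0$.* Write $G=P\times H$, with $P$ the Sylow $p$-subgroup. Dividing any of the groups $\Lambda(h)$ by $H$ does not change its homology. In particular, we may replace $\Lambda(g)$ by $P\times\mathbb T$.

Choose a basis of $P$. For a basis element $u$ of order $p^e$, write $P=\langle u\rangle\times P_1$, with $P_1$ generated by the other basis elements. Define an endomorphism of $P\times\mathbb T$ by
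$$\sigma_u(u^iw,\theta)=(w,\theta+i/p^e)\qquad(w\in P_1).$$
Choose $g_1\in H$ with $g_1^{p^e}=g$, and take $h=ug_1$ in (2). Since $\rho^e\sigma_u=\rho^e$, we get $x\equiv\sigma_ux$ for every $x\in H_n(B\Lambda(g))$.

The composite of all the $\sigma_u$ has image in $\mathbb T$. So $U(g)$ is generated by the image of $H_n(B\mathbb T)$. This group vanishes for odd $n$. For $n=2j>0$, apply (2) to the $p^s$-th root of $g$ in $H$. On $H_{2j}(B\mathbb T)$ the map $\rho^s$ is multiplication by $p^{sj}=0$. Hence $U(g)=0$.

The two steps show that every $U(g)$ vanishes. ∎

Since $\delta$ is natural for inclusions of subgroups, we obtain the following.

**Corollary 4.2.** *Let $G$ be any finite group, $A\le G$ an abelian subgroup, $g\in A$ and $n\ge1$. Then $H_n(B\Lambda_A(g);W_s)$ maps to zero in $U_n(s)$.*

The group $H_1(B\Lambda(g))=(C(g)/\langle g\rangle)^{\rm ab}$ is generated by classes coming from the abelian subgroups $\langle g,c\rangle$. So $U_1(s)=0$, and **Lemma 3.1 applies to every finite group.**

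*Proof of Theorem B.* Let $P$ be a Sylow $p$-subgroup of $C(g)$. Then $A=P\langle g\rangle$ is abelian, and $\Lambda_A(g)$ has index prime to $p$ in $\Lambda(g)$. By transfer and Corollary 4.2, $U_n(s)=0$ for $n\ge1$. Lemma 3.1 gives $[K_n(kG)_p]=[\mathcal B_n]-[\mathcal A_n]$.

For $c\in\{g,g^p\}$, the group $\Gamma=(C(g)\times\mathbb R)/\langle(c,-1)\rangle$ is a central extension of $C(g)/\langle c\rangle$ by a circle. Over a Sylow $p$-subgroup this extension is abelian, hence split. Its class therefore has order $l$ prime to $p$, and $\Gamma/\mu_l\cong C(g)/\langle c\rangle\times S^1$. Thus
$$H_n(B\Gamma;W)\cong\bigoplus_{j\ge0}H_{n-2j}(C(g)/\langle c\rangle;W).$$
The term with $n=2j$ is torsion-free, and the formula follows. ∎

**Example.** Suppose the Sylow subgroups are elementary abelian. Elements of order prime to $p$ contribute nothing. For the others, $C(g)/\langle g^p\rangle\cong C_p\times C(g)/\langle g\rangle$, because this central extension splits over a Sylow subgroup. So $K_n(kG)_p\cong k^{d_n}$, where
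$$\sum_n d_nx^n=\frac{x}{(1-x^2)^2}\sum_{[g],\ p\mid{\rm ord}(g)}\ \sum_i\dim H_i(C(g)/\langle g\rangle;\mathbb F_p)\,x^i.$$
This recovers the main computations of [Mo]. The constant $C$ there is the number of conjugacy classes of elements of order divisible by $p$.

## 5. Proof of Theorem C

Put $R=W_s$. Call a class in $H^n(B\Lambda(g);R)$ *essential* if it restricts to zero on $\Lambda_A(g)$ for every abelian subgroup $A$ containing $g$.

Let $P$ be a nonabelian dihedral, semidihedral or quaternion group of order $2^{a+1}$, so that $a\ge2$. We use these standard facts:

* Its centre $\langle z\rangle$ has order $2$ and lies in $[P,P]$, and $P^{\rm ab}\cong C_2^2$.
* The quotient $D=P/\langle z\rangle$ is dihedral of order $2^a$.
* Every nonabelian subgroup of $P$ is again of one of the three types.
* $P$ has a faithful irreducible unitary representation $V$ of dimension $2$.

Embed $\Lambda=\Lambda_P(z)$ in $\mathrm{GL}(V)$ by $(c,\theta)\mapsto e^{\pi i\theta}c$. Then $\Lambda$ contains the scalar circle, with quotient $D$. Let $c_1,c_2\in H^*(B\Lambda;\mathbb Z)$ be the Chern classes of $V$.

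**Lemma 5.1.**

1. *$H_{2i}(B\Lambda;\mathbb Z)\cong\mathbb Z$, and $H_{2i-1}(B\Lambda;\mathbb Z)\cong(\mathbb Z/2)^{2\lceil i/2\rceil}\oplus(\mathbb Z/2^{a-1})^{\lfloor i/2\rfloor}$.*
2. *Nonzero essential classes in $H^n(B\Lambda;R)$ exist only when $s\ge a$ and $n=4i+2$. In that case the essential classes are the $\lambda c_1c_2^i$ with $\lambda\in2^{s-1}R$, and they form a group isomorphic to $k$.*
3. *The map $\rho^*$ kills the essential classes.*

*Proof.* The group $D$ acts on $\mathbb P(V)=S^2$ by rotations, with quotient a sphere. There are three nonfree orbits, with cyclic stabilizers $D_1,D_2,D_3$ of orders $2,2,2^{a-1}$. Put $O=\mathbb P(V)_{hD}$. The pair $(O,\coprod BD_i)$ has the homology and cohomology of $(S^2,\text{three points})$.

The first Chern class $\xi$ of the tautological line bundle restricts to a generator on the fibre of $\mathbb P(V)_{h\Lambda}\to O$. So $\mathbb P(V)_{h\Lambda}\simeq O\times BS^1$.

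(1) We have $H_1(O)=D^{\rm ab}$. The sequence of the pair gives $H_2(O)=\mathbb Z$ and $H_n(O)=\bigoplus_i H_n(D_i)$ for $n\ge3$. The projective bundle formula gives
$$H_n(B\Lambda)\oplus H_{n-2}(B\Lambda)\cong\bigoplus_{j\ge0}H_{n-2j}(O).$$
By induction and cancellation, $H_n(B\Lambda)\cong\bigoplus_{j\geq0}H_{n-4j}(O)$. This is (1).

(2) Let $\eta\in H^2(O;\mathbb Z)$ be the Euler class of the tangent bundle of $\mathbb P(V)$. It has degree $2$ on $S^2$, and the Chern roots of $V$ are $\xi$ and $\xi+\eta$.

No class $\eta'\in H^2(O;\mathbb Z)$ has degree $1$. Otherwise $\eta'+\xi$ would have degree $0$, and would come from a character of $\Lambda$ that is the identity on scalars. This is impossible, since $-1\in[\Lambda,\Lambda]$. So $\eta$ generates a free summand, and $\lambda\eta\ne0$ for $0\ne\lambda\in R$.

By the sequence of the pair, the kernel of $H^*(O;R)\to\prod H^*(BD_i;R)$ lies in degree $2$. It is generated by the pullback $\omega$ of the fundamental class of $S^2/D$. The same holds integrally. The integral class $2^{a-1}\eta$ lies in this kernel and has degree $2^a$, so it equals $\omega$.

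The stabilizers in $\Lambda$ of lines are abelian, and every abelian subgroup fixes a line. So a class on $B\Lambda$ is essential exactly when its image in $H^*(O;R)[\xi]$ vanishes on the three nonfree orbits. This means that the image is $\lambda\eta\xi^j$ with $\lambda\in2^{a-1}R$. For such $\lambda$ we have $\lambda\eta^2=0$, since this class has degree $4$ and vanishes on each $BD_i$.

By the projective bundle formula, $H^*(B\Lambda;R)$ is the kernel of integration along $\mathbb P(V)$. The integral of $\eta\xi^j$ is the sum of the $j$-th powers of the Chern roots. Hence the integral of $\lambda\eta\xi^j$ is
$$\lambda\big(\xi^j+(\xi+\eta)^j\big)=2\lambda\xi^j+j\lambda\eta\xi^{j-1}.$$
For $\lambda\ne0$, this vanishes exactly when $2\lambda=0$ and $j=2i$ is even. Such a $\lambda$ lies in $2^{a-1}R$ exactly when $s\ge a$. Finally, $\lambda\eta\xi^{2i}=\lambda c_1c_2^i$, because $c_1=2\xi+\eta$ and $c_2=\xi^2+\xi\eta$.

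(3) On $\Lambda'_P(z)=P\times\mathbb T$ we have $\rho^*c_1=2t+c_1(V|_P)$, where $t$ generates $H^2(B\mathbb T)$. The second term is killed by $2$. Since $2\lambda=0$ and $\lambda\in2R$, we get $\lambda\rho^*c_1=0$. ∎

*Proof of Theorem C.* Let $g$ be exceptional, and let $P$ be a Sylow $2$-subgroup of $C(g)$. Then $g=zw$, where $z$ is the central involution of $P$ and $w$ has odd order. Put $H=P\times\langle w\rangle$.

The group $\Lambda_H(g)$ has odd index in $\Lambda(g)$, and maps onto $\Lambda=\Lambda_P(z)$ with kernel of odd order. So with $2$-adic coefficients, $H^*(B\Lambda(g))$ is a direct summand of $H^*(B\Lambda)$. The same holds for $\Lambda'$, compatibly with $\rho$. Every abelian subgroup containing $g$ has a subgroup of odd index that contains $g$ and is $C(g)$-conjugate into $H$. Hence a class on $B\Lambda(g)$ is essential exactly when its image on $B\Lambda$ is.

In even degree $n$, both $H^n(B\Lambda(g);\mathbb Z_2)$ and $H^n(B\Lambda;\mathbb Z_2)$ have rank one. So the summand contains a class congruent to $c_1c_2^i$ modulo torsion. By Lemma 5.1(1), the torsion is killed by $2^{a-1}$. Therefore all essential classes of $B\Lambda$ lie in the summand. Thus the essential classes of $\Lambda(g)$ form the group described in Lemma 5.1(2), and $\rho^*$ kills them.

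Using the trace pairing on $R$, the dual of $U_n(s)$ is the group of families $x_g\in H^n(B\Lambda(g);R)$, indexed by conjugacy classes, such that
$$\varphi\rho^*x_g=\psi^*x_{g^2}\quad\text{for all }g.\tag{3}$$
Let $n\ge1$. We claim that the solutions are exactly the families of essential classes supported on exceptional elements.

Take a solution. By Corollary 4.2, every $x_g$ is essential. So $x_g=0$ whenever $C(g)$ has abelian Sylow $2$-subgroups. Any other nonexceptional element has odd order. Write it as $w^2$, with $w$ of odd order, and let $z$ be the central involution of a Sylow $2$-subgroup of $C(w)$. Then $g=zw$ is exceptional, and $\Lambda'(g)$ has odd index in $\Lambda(w^2)$. Thus $\psi^*$ is injective in (3), while $\rho^*x_g=0$. So $x_{w^2}=0$.

Conversely, let $g$ be exceptional and $x_g$ essential. We know that $\rho^*x_g=0$. If $h^2=g$, then $C(h)$ has a central element of order $4$, so its Sylow $2$-subgroups are abelian. By transfer, $\psi^*x_g=0$ on $\Lambda'(h)$. This proves the claim.

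Consequently $U_{n+1}(s)=0$ unless $n\equiv1\pmod4$. In that case $|U_{n+1}(s)|=|k|^N$, where $N$ is the number of exceptional classes with $a(g)\le s$. Equivalently,
$$\log_2|U_{n+1}(s)|=\sum_{[g]\text{ exceptional}}\big(\ell_s(W_{a(g)})-\ell_s(W_{a(g)-1})\big).$$
Lemma 3.1 now gives the general formula.

For $G=Q$, only $z$ is exceptional, and none of the groups involved has torsion in even-degree homology. In degree $2i-1$,
$$H_{2i-1}(B(Q\times\mathbb T))\cong(\mathbb Z/2)^{2\lceil i/2\rceil}\oplus(\mathbb Z/2^{a+1})^{\lfloor i/2\rfloor}.$$
So $z$ contributes $\lfloor i/2\rfloor([W_{a+1}]-[W_{a-1}])$ to the first sum, and the identity contributes zero. A noncentral $g$ has cyclic centralizer, and contributes $i([W_{c+1}]-[W_c])$, where $2^c=|C(g):\langle g\rangle|$. For each $0\le c\le a-2$ there are $2^{a-2-c}$ such classes in a fixed cyclic subgroup of index two. There are two more outside it, both with $c=0$. Adding these terms and the correction term gives the stated group. ∎

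## 6. Proof of Theorem D

Let $X$ be the cyclic bar construction of the pointed monoid of monomials in $A$. We use the following facts from [HM2, Theorem B], [AGHL, §§3–4] and [Sp, §4].

* There is an equivalence of cyclotomic spectra $\mathrm{THH}(A)\simeq\mathrm{THH}(k)\otimes\Sigma^\infty X$.
* We have $X=\bigvee_{m\in\mathbb N^r}X_m$. Each $X_m$ is a finite $\mathbb T$-complex, and is the smash product of the corresponding one-variable spaces.
* The Frobenius lift identifies $X_m'$ with $X_{pm}^{C_p}$. If $m\notin p\mathbb N^r$, then $X_m^{C_p}=*$.
* In one variable with exponent $a$, we have $X_0=S^0$. If $a\nmid m$, then $X_m\simeq S^\lambda\wedge(\mathbb T/C_m)_+$. If $a\mid m>0$, then $X_m$ is the cofibre of the projection $S^\lambda\wedge(\mathbb T/C_{m/a})_+\to S^\lambda\wedge(\mathbb T/C_m)_+$. Here $\lambda$ is a complex representation of dimension $\lfloor(m-1)/a\rfloor$.

Discard weight zero and use the reduced form of Theorem 2.1. Only finitely many weights contribute in each degree. Conjugating by $\varphi^{v_p(\gcd m)}$ in weight $m$ turns $\rho-\varphi\psi$ into $\rho-\psi$. So the answer for $k$ is the answer for $\mathbb F_p$ tensored with $W$, and we may assume $k=\mathbb F_p$.

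**The chain complexes.** Put $M_m=\widetilde C_*(X_m;\mathbb Z_p)$ and $O_u=C_*(\mathbb T/C_{p^u};\mathbb Z_p)$, as complexes with $\mathbb T$-action. Tensor products and reductions modulo $p^s$ are derived. In one variable, the Thom isomorphism gives
$$M_m\simeq O_{v_p(m)}[2\lfloor m/a\rfloor]\quad(a\nmid m),\qquad M_m\simeq(\mathbb Z_p/a)[2m/a-1]\quad(a\mid m>0).\tag{4}$$
The second complex has trivial action, since it has at most one nonzero homology group.

For $u\le u'$, the $\mathbb T$-space $\mathbb T/C_{p^u}\times\mathbb T/C_{p^{u'}}$ is the product of $\mathbb T/C_{p^u}$ with a circle carrying the trivial action. So $O_u\otimes O_{u'}\simeq O_u\oplus O_u[1]$. Likewise $\mathbb Z/p^v\otimes\mathbb Z/p^{v'}\simeq\mathbb Z/p^v\oplus\mathbb Z/p^v[1]$ for $v\le v'$.

Hence, in any number of variables, $M_m$ is a sum of shifts of $N=O_u\otimes\mathbb Z/p^v$, where
$$u=\min\{v_p(m_i):a_i\nmid m_i\},\qquad v=\min\{v_p(a_i):a_i\mid m_i>0\}.$$
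An empty minimum is $\infty$, and the corresponding factor of $N$ is omitted.

**Vanishing of $U_n(s)$.** For a complex $M$ with $\mathbb T$-action, let $I:M\to M_{h\mathbb T}$ be the natural map. Consider also the norm fibre sequence
$$\Sigma^{-2}M^{t\mathbb T}\xrightarrow{\partial}M_{h\mathbb T}\to\Sigma^{-1}M^{h\mathbb T}.$$
If $M$ has homology only in degrees $0$ and $1$, then $I$ is onto in degree $0$ and $\partial$ is onto in positive degrees. By the decomposition above, $M_m/p^s$ is a sum of shifts of such complexes. Thus
$$H_*((M_m/p^s)_{h\mathbb T})=\operatorname{im}I+\operatorname{im}\partial.$$

We have $\rho I=I$ and $\psi I=I\psi$. So $Ix\equiv I\psi x\equiv I\psi^2x\equiv\cdots$ in $U_n(s)$. The connectivity of $X_{p^jm}$ tends to infinity with $j$. Hence $\operatorname{im}I$ maps to zero in $U_n(s)$.

The Tate construction vanishes on the mod $p^s$ chains of any orbit $\mathbb T/C_l$ with $p\nmid l$. This has two consequences, by the standard localization argument (compare [Sp]).

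* If $m\notin p\mathbb N^r$, then $\operatorname{im}\partial=0$ in weight $m$.
* The map $\psi:(M'_m/p^s)^{t\mathbb T}\to(M_{pm}/p^s)^{t\mathbb T}$ is an equivalence. So every element of $\operatorname{im}\partial$ in weight $pm$ has the form $\psi x$, and is congruent to the element $\rho x$ of weight $m$.

Induction on the weight gives $U_n(s)=0$ for all $n$ and $s$. By Lemma 3.1, $[K_n(A)_p]=[\mathcal B_n]-[\mathcal A_n]$.

**The count.** If $u=\infty$, the action on $N$ is trivial and $N$ contributes nothing. For finite $u$ we have $O_u'\simeq O_{u+1}$, so
$$H_*(N_{h\mathbb T})=H_*(C_{p^u};\mathbb Z/p^v),\qquad H_*(N'_{h\mathbb T})=H_*(C_{p^{u+1}};\mathbb Z/p^v),$$
with coefficients $\mathbb Z_p$ if $v=\infty$.

These groups are isomorphic if $v\le u$. If $u<v$, one copy of $\mathbb Z/p^u$ is replaced by $\mathbb Z/p^{u+1}$. This happens in every positive degree if $v<\infty$, and in every odd degree if $v=\infty$. In both cases, the generating function for these degrees is $x/((1+x)(1-x^2))$ times the Poincaré series of $N/p$.

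The number of summands of order at least $p^e$ is affected exactly when $u=e-1$ and $v\ge e$. By (4), the sum of the Poincaré series of $M_m/p$ over all $m\in\mathbb N^r$ with $u\ge h$ and $v\ge e$ is $\prod_iS^h_{a_i}$. Subtracting the case $h=e$ from the case $h=e-1$ proves the formula.

The group algebra of an abelian $p$-group is the case $a_i=p^{\alpha_i}$. There $S^h_{p^\alpha}=p^{\alpha-h}/(1-x)$ if $\alpha\ge e$, and $S^h_{p^\alpha}=1$ otherwise. This gives the last assertion. ∎

## 7. Proof of Theorem E

Cohomology in this section has coefficients in $\mathbb F_p$. Let $\Gamma$ be a compact Lie group. Then $H^*(B\Gamma)$ is finitely generated, with Krull dimension equal to the $p$-rank of $\Gamma$ [Qu]. If this rank is at most $r+1$, put
$$\deg\Gamma=\lim_{x\to1}(1-x)^{r+1}\sum_n\dim H^n(B\Gamma)\,x^n.$$
Let $E$ run over the conjugacy classes of elementary abelian $p$-subgroups of rank $r+1$. We use two known results.

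* The kernel of $H^*(B\Gamma)\to\prod_EH^*(BC_\Gamma(E))$ has Krull dimension at most $r$. This follows from Duflot's localization theorem [Du], which shows that the kernel vanishes at the minimal prime attached to each $E$.
* Lynn's formula ([Ly]; see also [BD]) states that
$$\deg\Gamma=\sum_E\frac{\deg C_\Gamma(E)}{|N_\Gamma(E):C_\Gamma(E)|}.$$

Let $X=LBG$. Let $h_n,a_n,b_n$ be the dimensions of $H^n(X)$, $H^n(X_{h\mathbb T})$ and $H^n(X'_{h\mathbb T})$ respectively. Then $h_n=\dim_k\mathrm{HH}_n(kG)=O(n^{r-1})$, and $\sum h_nx^n$ has a pole of order exactly $r$ at $1$.

**The map $\rho$.** The fibration $X'_{h\mathbb T}\to B\mathbb T$ becomes trivial over $BC_p$, and $H^*(B\mathbb T)$ injects into $H^*(BC_p)$. So its Serre spectral sequence collapses, and
$$b_n=\sum_{j\ge0}h_{n-2j}.$$
Let $t$ generate $H^2(B\mathbb T)$. Then $\rho^*t=pt=0$, so $\rho^*$ factors through $H^*(X_{h\mathbb T})/(t)$. This ring injects into $H^*(X)$ by the Gysin sequence. Thus $\rho^*$ has rank at most $h_n=O(n^{r-1})$ in degree $n$.

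**The map $\psi$.** Fix $w\in G$ and put $\Gamma=\Lambda(w)$. It is an extension of $\mathbb T$ by $C(w)$, so its $p$-rank is at most $r+1$.

Let $Z$ be the set of elements of order $p$ in $\Gamma$ that lie over $-1/p\in\mathbb T$. These are exactly the elements $z=(g,-1/p)$ with $g^p=w$, and $C_\Gamma(z)=\Lambda'(g)$. Hence the part of $\psi$ over $B\Gamma$ is
$$\coprod_{[z]\in Z/\Gamma}BC_\Gamma(z)\to B\Gamma.$$

An elementary abelian $E\le\Gamma$ of rank $r+1$ must map onto $C_p\subset\mathbb T$. So $|E\cap Z|=p^r$. In particular, each $C_\Gamma(E)$ lies in some $C_\Gamma(z)$. By Duflot's theorem, $\ker\psi^*$ has dimension $O(n^{r-1})$ in degree $n$. Together with the bound on the rank of $\rho$, this gives
$$\dim U_n(1)=O(n^{r-1}).$$

Every elementary abelian subgroup of rank $r+1$ in $C_\Gamma(z)$ contains $z$. Apply Lynn's formula to each $C_\Gamma(z)$, and count the pairs $(z,E)$ up to conjugacy:
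$$\sum_{[z]}\deg C_\Gamma(z)=\sum_E\frac{|E\cap Z|\,\deg C_\Gamma(E)}{|N_\Gamma(E):C_\Gamma(E)|}=p^r\deg\Gamma.\tag{5}$$

**Asymptotics.** By finite generation, $a_n=\alpha(n)n^r+O(n^{r-1})$ with $\alpha$ periodic. The Gysin sequence gives $a_{n+2}-a_n=O(n^{r-1})$, so $\alpha$ has period dividing $2$.

The rational Betti numbers of $X_{h\mathbb T}$ are bounded. Universal coefficients therefore give $a_n=\tau_n+\tau_{n-1}+O(1)$, where $\tau_n\le a_n$ counts the $p$-primary cyclic summands of $H_n(X_{h\mathbb T};\mathbb Z)$. Hence $\sum_{m\le n}(-1)^ma_m=O(n^r)$, which forces $\alpha$ to be constant.

The same argument gives $b_n=\beta n^r+O(n^{r-1})$. Here $\beta>0$, because $\sum b_nx^n$ has a pole of order $r+1$ at $1$. Summing (5) over the classes $[w]$ gives $\beta=p^r\alpha$. Finally, sequence (1) with $s=1$ yields
$$\dim_{\mathbb F_p}K_n(kG;\mathbb Z/p)=[k:\mathbb F_p](b_n-a_n)+O(n^{r-1})=[k:\mathbb F_p](1-p^{-r})\,b_n+O(n^{r-1}).\qquad∎$$
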